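# Hyperbolic manifolds with particles: local rigidity below 2π and uniformization up to π

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moroianu and Schlenker proved that convex co-compact hyperbolic cone 3-manifolds with singular lines going to infinity are locally parametrized by their cone angles and marked conformal boundary, provided the angles are less than $\pi$. We prove this for all angles less than $2\pi$ and vertices of any valence. For fixed angles at most $\pi$ we prove a global version: in any topology, each component of the deformation space maps homeomorphically onto Teichmüller space. We also show that the global statement fails for every angle in $(\pi,2\pi)$, which answers a question of Lecuire and Schlenker.

## 1. Introduction

### Setting

Let $\bar M$ be a compact, connected, oriented 3-manifold with non-empty boundary and interior $M$. Let $\Sigma\subset\bar M$ be a finite, tame, properly embedded graph with edge set $\mathcal E$. Edges are circles or arcs. Each end of an arc is either an interior *vertex*, of any valence $\ge3$, or a univalent *marked point* of $\partial\bar M$. Put $M_r=M\setminus\Sigma$. To exclude elementary examples, we assume that each component of $\partial\bar M\setminus\Sigma$ has negative Euler characteristic, as is implicit in [MS, §6.4].

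Let $C_\theta$ be the flat cone of angle $\theta$, with local coordinate $w$. Put $V_\theta=C_\theta\times(0,\infty)$ and $\bar V_\theta=C_\theta\times[0,\infty)$. The metric of $V_\theta$, in half-space and cylindrical coordinates, is
$$x^{-2}(|dw|^2+dx^2)=dr^2+\sinh^2r\,d\varphi^2+\cosh^2r\,dy^2 .$$

A *hyperbolic cone metric* is a complete length metric in which each point is the centre of a *standard ball*, meaning a truncated hyperbolic cone over a spherical cone metric on $S^2$. A *structure* on $(\bar M,\Sigma)$ is a hyperbolic cone metric on $M$ such that:

* the singular locus is $\Sigma\cap M$, and all cone angles lie in $(0,2\pi)$;
* each point of $\partial\bar M$ has a neighbourhood mapped homeomorphically onto an open subset of some $\bar V_\theta$, locally isometrically on $M$ (with $\theta=2\pi$ at unmarked points).

The convex co-compact manifolds with particles of [MS] are structures [MS, §3.2].

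Given a structure $g$, we also write $x$ for a defining function of $\partial\bar M$ that equals the model height near the marked points. Then $\operatorname{Hess}(1/x)=x^{-1}(g+O(x))$. So for small $\varepsilon$, the compact set $\{x\ge\varepsilon\}$ contains every geodesic segment with endpoints in it. This is the convexity condition used in [MS, LS].

Let $\mathcal C$ be the set of isotopy classes of structures. We topologize it by $d_L$, the infimum of $\log L$ over pairs of $L$-bi-Lipschitz representatives. Let $\mathcal T$ be the Teichmüller space of $\partial\bar M$ with its marked points, with Teichmüller distance $d_{\mathcal T}$. The conformal boundary and the cone angles define maps $c:\mathcal C\to\mathcal T$ and $\Theta:\mathcal C\to(0,2\pi)^{\mathcal E}$. Put $\mathcal C_\theta=\Theta^{-1}(\theta)$.

### Previous results

When $\Sigma$ reaches infinity, local rigidity is known for angles $<\pi$, by Moroianu and Schlenker [MS]. They remark that this bound "appears to be necessary".

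Larger angles have been treated when the singular locus is compact. Hodgson–Kerckhoff [HK] and Bromberg [Br] allow closed singular curves of angle $\le2\pi$. Mazzeo–Montcouquiol [MM], Montcouquiol [Mo] and Weiss [W3] allow graphs in closed manifolds, with angles $<2\pi$.

Kojima [Ko] and Weiss [W2] proved global rigidity of closed cone-manifolds with angles $\le\pi$. Lecuire and Schlenker [LS] proved that $c:\mathcal C_\theta\to\mathcal T$ is a homeomorphism in the quasi-Fuchsian case, where $\bar M=S\times[-1,1]$ with vertical singular lines, for angles $<\pi$. They leave other topologies open, and state that they do not know whether their theorem extends to angles $<2\pi$.

### New results

**Theorem A.** *The map $(c,\Theta):\mathcal C\to\mathcal T\times(0,2\pi)^{\mathcal E}$ is a local homeomorphism. An infinitesimal deformation of a structure that fixes $c$ and $\Theta$ to first order is trivial.*

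**Theorem B.** *Let $\theta\in(0,\pi]^{\mathcal E}$, and let $\mathcal C_0$ be a connected component of $\mathcal C_\theta$. Then $c:\mathcal C_0\to\mathcal T$ is a homeomorphism, and*
$$d_L(g,g')\le C_0\,d_{\mathcal T}(c(g),c(g'))\qquad(g,g'\in\mathcal C_0),$$
*where $C_0$ is an absolute constant, independent of $\bar M$, $\Sigma$ and $\theta$.*

**Theorem C.** *Let $\theta\in(\pi,2\pi)$, and let $S$ be a closed oriented surface of genus $\ge1$. There is a path of quasi-Fuchsian structures on $S\times[-1,1]$, with eight particles of angle $\theta$, that starts at a Fuchsian structure and leaves every compact subset of $\mathcal C_\theta$, while its conformal boundary converges in $\mathcal T$.*

Thus the bound $\pi$ in Theorem B is optimal, and the question of [LS] has a negative answer. We do not prove that $\mathcal C_\theta$ is connected, so uniqueness in Theorem B holds within a deformation class. The bound $2\pi$ in Theorem A is the same as in the closed case, where there are infinitesimally flexible examples with larger angles [Iz].

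We use the cohomological framework of [HK] and the lift of vector fields at infinity from [Br, MS]. For closed cone-manifolds, Lemma 2 is in substance due to Weiss [W1, W3]; our proof needs no spectral theory on the links. The main new step for Theorem B is Proposition 5. It balances the inflexibility inequality of Brock–Bromberg [BB] against Bishop–Gromov volume growth, and gives a pointwise bound that holds also in the thin part. For non-singular manifolds the estimate in Theorem B is classical [Re].

## 2. Analysis on complete cone-manifolds

In this section $M$ is any complete oriented hyperbolic cone 3-manifold with angles $<2\pi$. Sections are defined on $M_r$, but "locally" refers to neighbourhoods of all points of $M$. We write $H^1=\{s:\ s,\nabla s\in L^2\}$.

**Lemma 1.** *$C_c^\infty(M_r)$ is dense in $H^1$.*

*Proof.* Locally, the $r$-neighbourhood of $\Sigma$ has volume $O(r^2)$. Logarithmic cutoffs therefore give Lipschitz functions $0\le\eta_j\le1$, vanishing near $\Sigma$, with $\eta_j\to1$ on $M_r$ and $d\eta_j\to0$ locally in $L^2$. By completeness we may assume that $s$ has bounded support. Replacing $s$ by $s/\max(1,|s|/n)$, we may assume it is bounded. Then $\eta_js\to s$ in $H^1$, and we mollify. ∎

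**Lemma 2.** *Let $F$ be the trivial line bundle, or let $F=TM_r$ and assume all angles are $\le\pi$. Let $s$ be a smooth $F$-valued 1-form, and put $Ps=(d_\nabla s,\delta_\nabla s)$. If $s,Ps\in L^2$, then $s\in H^1$.*

*Proof.* By Lemma 1 and Bochner's formula, the graph norm of $P$ is equivalent to the $H^1$ norm on $H^1$. So it suffices to approximate $s$ in graph norm by elements of $H^1$.

By completeness and a partition of unity, we may assume that $s$ is supported in a small standard ball about a singular point. This ball is conformal, with a positive Lipschitz factor, to a ball in a Euclidean cone. Passing to the flat metric and connection changes our operators only by bounded factors and bounded zeroth-order terms. So assume the metric is flat. Then $\|\nabla s\|=\|Ps\|$ for compactly supported elements of $H^1$.

*Edge points.* The model is $C_\theta\times\mathbb R_y$. Convolving in $y$ and truncating the Fourier series in $\varphi$, we may assume that $\partial_ys\in L^2$ and that $s$ has finitely many modes. After complexifying, $F$ splits into flat line bundles with holonomy $e^{\pm im\theta}$. Here $m=0$ in the first case, and $m\in\{0,\pm1\}$ in the second.

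In a parallel frame write $s=\psi\,dw+\psi'\,d\bar w+f\,dy$, with $w=re^{i\varphi}$. The hypotheses give $\nabla f,\ \partial_{\bar w}\psi,\ \partial_w\psi'\in L^2$. By conjugation it suffices to show $\nabla\psi\in L^2$.

The modes of $\psi$ are $e^{i\nu\varphi}$ with $\nu\in m-1+\frac{2\pi}{\theta}\mathbb Z$. The angle hypothesis gives $\nu\notin(-1,0)$. For a single mode, with $t=\log r$, we know that
$$\partial_t\psi-\nu\psi\in L^2(dt\,dy),$$
and we need $\partial_t\psi,\ \nu\psi\in L^2(dt\,dy)$. This is clear if $\nu=0$.

If $\nu\neq0$, the Fourier transform in $t$ gives a solution $\psi_0$ of the same equation with $\psi_0,\partial_t\psi_0\in L^2(dt\,dy)$. Then $\psi-\psi_0=b(y)e^{\nu t}$. If $\nu>0$, then $b=0$ because $\psi$ vanishes for large $t$. If $\nu\le-1$, then $b=0$ because $\psi\in L^2(e^{2t}dt\,dy)$.

*Vertices.* Let $r$ be the distance to the vertex. It suffices to prove $s/r\in L^2$. Indeed, cutting $s$ off near the vertex then converges in graph norm, and the edge case applies to the cut-off forms.

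Put
$$\chi=\frac r{r+\varepsilon},\qquad b=\frac{r\chi'}{\chi}=\frac{\varepsilon}{r+\varepsilon},\qquad u=|s|,\qquad f=\chi u .$$
Since $\chi s/r\in L^2$, the same cutoff argument gives $\chi s\in H^1$. Hence
$$\|\nabla(\chi s)\|^2=\|P(\chi s)\|^2\le(\|Ps\|+\|bf/r\|)^2\le\tfrac{11}{10}\|bf/r\|^2+11\|Ps\|^2. \tag{1}$$

A symmetric traceless $3\times3$ matrix $S$ satisfies $|Se|^2\le\frac23|S|^2$ for unit vectors $e$. Thus $|du|\le\sqrt{2/3}\,|\nabla s|+|Ps|$, and so $\frac75|du|^2\le|\nabla s|^2+C|Ps|^2$. It follows that
$$|\nabla(\chi s)|^2=|df|^2+\chi^2(|\nabla s|^2-|du|^2)\ge f_r^2+\tfrac25(f_r-bf/r)^2-C|Ps|^2 .$$

Put $t=\log r$ and $\phi=r^{1/2}f$. Then $\phi$ and $\phi_t$ are square integrable on $\mathbb R\times\text{link}$, and $b_t=-b(1-b)$. Integrating by parts in $t$, the first two terms on the right have integral
$$\int\Big((\phi_t-\tfrac12\phi)^2+\tfrac25\big(\phi_t-(\tfrac12+b)\phi\big)^2\Big)=\int\Big(\tfrac75\phi_t^2+\big(\tfrac7{20}+\tfrac45b^2\big)\phi^2\Big).$$
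Compare this with (1), using $\|bf/r\|^2=\int b^2\phi^2$ and $b\le1$. We get
$$\tfrac1{20}\|\chi s/r\|^2=\tfrac1{20}\int\phi^2\le C\|Ps\|^2 .$$
Now let $\varepsilon\to0$. ∎

### The bundle of Killing fields

Let $E$ be the flat bundle of local Killing fields. As a real bundle, $E=TM_r\otimes\mathbb C$, with connection
$$D_Vs=\nabla_Vs+iV\times s ;$$
see [MS, §2.2]. The real part of an element of $E_p$ is the value of the Killing field at $p$.

Regard an $E$-valued 1-form $\omega$ as a complex matrix. Put $\operatorname{curl}\omega=*d_\nabla\omega$ and $a(\omega)=\sum_je_j\times\omega(e_j)$, where $(e_j)$ is an orthonormal frame. Thus $a(\omega)=0$ exactly when $\omega$ is symmetric. For a section $s$,
$$a(Ds)=\operatorname{curl}s-2is,\qquad\operatorname{tr}Ds=\operatorname{div}s. \tag{2}$$
The identity $\omega U\times V+U\times\omega V=((\operatorname{tr}\omega)I-\omega^T)(U\times V)$ shows that $\omega$ is $D$-closed if and only if
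$$\operatorname{curl}\omega=i\big(\omega^T-(\operatorname{tr}\omega)I\big). \tag{3}$$
Taking the trace of (3) gives
$$\operatorname{div}a(\omega)=-2i\operatorname{tr}\omega. \tag{4}$$

Call $\omega$ *harmonic* if it is closed, symmetric and traceless. Then $\operatorname{curl}\omega=i\omega$. Applying $a$ to this equation gives $\delta_\nabla\omega=0$.

**Proposition 3.** *Let $\omega_0$ be smooth and closed, with $a(\omega_0),\operatorname{tr}\omega_0\in L^2$. Then $\omega_0-Ds$ is harmonic for some smooth $s\in H^1$.*

*Proof.* For $\phi\in C_c^\infty(M_r)$ we have $\|(\operatorname{curl}+2i)\phi\|^2=\|\operatorname{curl}\phi\|^2+4\|\phi\|^2$. By duality, $\operatorname{curl}s-2is=a(\omega_0)$ has a distributional solution $s\in L^2$ on $M_r$. Taking the divergence and using (4) gives $\operatorname{div}s=\operatorname{tr}\omega_0$. So $s$ is smooth by elliptic regularity, and lies in $H^1$ by Lemma 2. Now apply (2). ∎

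**Proposition 4.** *Let $\omega_0\in L^2$ be smooth and closed. Suppose that near each singular point, either $\operatorname{Re}\omega_0$ is bounded, or $\omega_0=D\sigma$ with $\sigma$ locally in $H^1$. Then $\omega_0$ is exact.*

*Proof.* Let $\mathcal D$ be the closure of $C_c^\infty(M_r)$ in the norm $\|A\|+\|\operatorname{curl}A\|$. By Lemma 1 and (3), $\operatorname{Re}D\sigma\in\mathcal D$ for every $\sigma\in H^1$.

For forms with $A,\operatorname{curl}A\in L^2$, membership in $\mathcal D$ is a local condition, by completeness. It holds where $A$ is bounded, by the cutoffs $\eta_j$. Hence $\operatorname{Re}\omega_0\in\mathcal D$.

Take $s$ from Proposition 3 and write $\omega_0-Ds=A+iB$. Then $A\in\mathcal D$, $B\in L^2$, $\operatorname{curl}A=-B$ and $\operatorname{curl}B=A$. Therefore
$$-\|B\|^2=\langle\operatorname{curl}A,B\rangle=\langle A,\operatorname{curl}B\rangle=\|A\|^2,$$
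so $\omega_0=Ds$. ∎

**Proposition 5.** *There is an absolute constant $C$ with the following property. If all angles are $\le\pi$, and $\omega$ is harmonic and locally $L^2$, then*
$$|\omega(p)|^2\le\frac{C}{\operatorname{Vol}B(p,R)}\int_{B(p,R)}|\omega|^2\qquad(p\in M_r,\ R\ge1).$$

*Proof.* Write $B_R=B(p,R)$. By Lemma 2 with $F=TM_r$, the form $\omega$ is locally in $H^1$.

For a compactly supported Lipschitz function $\eta\ge0$, Lemma 1 justifies the identity $\langle\operatorname{curl}\omega,\eta\omega\rangle=\langle\omega,\operatorname{curl}(\eta\omega)\rangle$ of Hermitian products. Since $\operatorname{curl}\omega=i\omega$, it gives
$$2\int\eta|\omega|^2\le\int|d\eta|\,|\omega|^2 .$$
Take $\eta=(e^{-2\max(d,1)}-e^{-2R})_+$, where $d=d(p,\cdot)$. We obtain
$$\int_{B_1}|\omega|^2\le e^{2-2R}\int_{B_R}|\omega|^2. \tag{5}$$

Because the angles are $<2\pi$, minimizing geodesics between regular points avoid $\Sigma$. So the Bishop–Gromov inequality and the segment inequality [CC] hold with the same proofs and constants as on complete 3-manifolds with $\operatorname{Ric}\ge-2$. In particular,
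$$\operatorname{Vol}B_R\le Ce^{2R}\operatorname{Vol}B_1, \tag{6}$$
and balls of radius $\le2$ satisfy volume doubling and a Poincaré inequality with absolute constants.

We have $(d_\nabla\delta_\nabla+\delta_\nabla d_\nabla)\omega=-\omega$. Bochner's formula and Kato's inequality give $\operatorname{div}\nabla|\omega|\ge-C|\omega|$ weakly on $M_r$. By Lemma 1 this also holds across $\Sigma$. Under doubling and Poincaré inequalities, Moser iteration gives the mean value inequality for non-negative weak subsolutions [St]:
$$|\omega(p)|^2\le\frac C{\operatorname{Vol}B_1}\int_{B_1}|\omega|^2 .$$
Combine this with (5) and (6). The exponentials cancel. ∎

## 3. Bi-Lipschitz control of charts

We return to the setting of §1.

**Lemma 6.** *Fix a structure $g$ and $L\ge1$. Let $g'$ be any structure that is $L$-bi-Lipschitz to $g$.*

1. *If $B_g(p,R)$ is standard, then so is $B_{g'}(p,R/L)$.*
2. *Each $\xi\in\partial\bar M$ has a half-space neighbourhood $U$ carrying a $g'$-chart that is an $L'$-bi-Lipschitz embedding of $(U\cap M,g)$ in the model. Both $U$ and $L'$ are independent of $g'$.*

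*Proof.* (1) The fundamental group of $B_g(p,R)\setminus\Sigma$ is carried by arbitrarily small neighbourhoods of $p$. So its $g'$-holonomy fixes the point $o\in\mathbb H^3$ to which $p$ develops.

Developing a minimizing geodesic shows that $d_{g'}(p,q)=d(o,\operatorname{dev}'q)$ for regular $q\in B_{g'}(p,R/L)$. The radial field from $o$ pulls back to the regular part of this punctured ball. Its flow lines cannot hit an edge, because the edges develop to lines through $o$. The flow identifies the ball with the cone over its link.

(2) A locally $L$-bi-Lipschitz local homeomorphism from a ball of radius $R$ in $\mathbb H^3$ to $\mathbb H^3$ is $L$-bi-Lipschitz on the concentric ball of radius $R/L^2$. To see this, invert it on a ball of radius $R/L$ by lifting geodesics. Also, paths that are quasi-geodesics on a large enough scale are global quasi-geodesics, with uniform constants [CDP, Ch. 3].

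Hence a locally $L$-bi-Lipschitz local homeomorphism from a half-space to $\mathbb H^3$ is $L'$-bi-Lipschitz on a definite smaller half-space. It extends there to an embedding of the closure in $\bar{\mathbb H}^3$, which is a chart by invariance of domain. Applied to $\operatorname{dev}'$, this settles unmarked points.

Let $\xi$ be marked, with angles $\theta$ and $\theta'$ for $g$ and $g'$. We claim that on a definite half-space $\{y<y_0\}$, regular points do not develop to the axis $\ell$ of the meridian holonomy.

Choose $R\gg R_1\gg1$, depending only on $g$ and $L$, and then choose $y_0$ very negative. By (1), along each radial $g$-geodesic the developed distance to $\ell$ lies in $[r/L,Lr]$ for $r\le R$. By the facts above, the part $r\ge R_1$ of this ray develops to a uniform quasi-geodesic. If it met $\ell$ at some $r>R$, the Morse lemma and convexity of $d(\cdot,\ell)$ would give $R/L\le LR_1+C$. This is a contradiction, which proves the claim.

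So $\operatorname{dev}'$ lifts to the universal cover of $\mathbb H^3\setminus\ell$, and induces a $g'$-local isometry $\{y<y_0\}\to V_{\theta'}$. Since $L^{-2}\le\theta'/\theta\le L^2$, rescaling $\varphi$ identifies both $V_\theta$ and $V_{\theta'}$ with $\mathbb H^3$, with uniform bi-Lipschitz constants. The half-space statement now applies. ∎

**Corollary 7.** *If $\theta\in(0,\pi]^{\mathcal E}$, every $d_L$-Cauchy sequence in $\mathcal C_\theta$ converges.*

*Proof.* Pass to a subsequence, and choose representatives so that $g_{n+1}$ is $\exp(2^{-n})$-bi-Lipschitz to $g_n$. The distance functions converge in the bi-Lipschitz sense.

By Gauss–Bonnet all vertices are trivalent. Their links are doubled triangles, determined by $\theta$. So the local models do not depend on $n$. By Lemma 6 and Arzelà–Ascoli, normalized charts subconverge to charts for the limit, both in $M$ and at infinity. ∎

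## 4. Holonomy

Fix a structure $g$, with developing map $\operatorname{dev}$ and holonomy $\rho_0:\Gamma=\pi_1M_r\to G=PSL_2(\mathbb C)$. Cohomology has coefficients in $\mathfrak g=\mathfrak{sl}_2(\mathbb C)$, twisted by $\operatorname{Ad}\rho_0$. Let $N$ be $\bar M$ minus an open regular neighbourhood of $\Sigma$. Let $k$ be the number of closed edges, and $n_v$ the valence of a vertex $v$.

The group $H^0$ vanishes on each component of $\partial\bar M\setminus\Sigma$, and on each punctured vertex link. Indeed, an invariant element of $\mathfrak g$ defines a holomorphic vector field on that surface. Near a puncture it is invariant under a non-trivial rotation, so it is a multiple of $z\partial_z$, where $z=w^{2\pi/\theta}$. Since the punctured surface has negative Euler characteristic, the field vanishes.

**Lemma 8.** *Near $\rho_0$, the variety $\operatorname{Hom}(\Gamma,G)$ is smooth, with tangent space $Z^1$ at $\rho_0$. Moreover*
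$$\dim_{\mathbb R}H^1(N)=\dim_{\mathbb R}\mathcal T+2|\mathcal E|+\sum_v(2n_v-6). \tag{7}$$

*Proof.* This is Thurston's count, as used in [HK, Br]. By Proposition 4, compactly supported closed forms are exact. So $H^1(N)$ injects into $H^1(\partial N)$, and by Poincaré duality the image has half the dimension.

The group $H^0$ is one-dimensional on each of the $k$ tori around closed edges, and zero on the other components of $\partial N$. Since $\chi(\partial N)=2\chi(N)$, we get $\dim_{\mathbb C}H^1(N)=k-3\chi(N)$. Formula (7) follows from
$$\chi(\partial N)=\chi(\partial\bar M\setminus\Sigma)+\sum_v(2-n_v),\qquad \#\{\text{marked points}\}+\sum_vn_v=2(|\mathcal E|-k).$$

Since $\partial N$ has a component other than the $k$ tori, $N$ collapses to a 2-complex containing them. So $\Gamma$ has a presentation with $p$ generators and $q$ relators, where $1-p+q=\chi(N)$, and $k$ of the relators are commutators of a meridian and a longitude.

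Each longitude is loxodromic. Near $\rho_0$, its commutator relation therefore amounts to two equations, saying that the meridian fixes both of its fixed points. Thus $\operatorname{Hom}(\Gamma,G)$ is cut out of $G^p$ by $3q-k$ equations. The kernel of their differential lies in $Z^1$, which has dimension $3+k-3\chi(N)=3p-(3q-k)$. So the equations have maximal rank. ∎

Let $\mathcal S$ be a small slice through $\rho_0$, transverse to its conjugacy class, so that $T_{\rho_0}\mathcal S\cong H^1(N)$. We define three kinds of smooth functions on $\mathcal S$.

**Angles.** The meridian of $e$ has holonomy conjugate to $w\mapsto e^{i\theta_e(\rho)}w$, with $\theta_e(\rho)\in\mathbb C$ close to the cone angle. A cocycle $\zeta$ satisfies $d\theta_e(\zeta)=0$ exactly when it restricts to a coboundary on the meridian. Put $\beta_e=\theta_e(\rho)/\theta_e(\rho_0)$.

**Conformal boundary.** Deform the developing map of $\partial\bar M\setminus\Sigma$ smoothly to $\rho$-equivariant maps $\operatorname{dev}_\rho$, requiring
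$$\operatorname{dev}_\rho=I_\rho\big(|w|e^{i\beta_e\varphi}\big),\qquad I_\rho\in G,$$
near each marked point. This is the usual Ehresmann–Thurston construction [CEG, §I.1.7]: equivariant maps are sections of a flat bundle, and nearby sections remain local diffeomorphisms on compact sets. The Beltrami coefficient of $\operatorname{dev}_\rho$ depends smoothly on $\rho$ in $L^\infty$. It defines $c(\rho)\in\mathcal T$.

**Vertices.** Let $\Gamma_v$ be the fundamental group of the punctured link of $v$. It is free of rank $n_v-1$. The $n_v$ complex angles form a submersion on $\operatorname{Hom}(\Gamma_v,G)$ at $\rho_0$, because the cokernel of their differential embeds in $H^2_c\cong(H^0)^*=0$. So they are all real on a submanifold of real dimension $5n_v-6$.

Inside it, the representations fixing a point of $\mathbb H^3$ form a submanifold of dimension $3(n_v-1)+3$. Here the fixed point varies smoothly, since it is the intersection of two distinct meridian axes. Choose $2n_v-6$ independent defining functions for the smaller submanifold in the larger one, and extend them smoothly. This gives $q_v:\mathcal S\to\mathbb R^{2n_v-6}$.

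Let $\mathcal S_{\rm cone}\subset\mathcal S$ be the set where all $\theta_e$ are real and all $q_v$ vanish.

**Proposition 9.** *For $\rho\in\mathcal S_{\rm cone}$ near $\rho_0$ there is a structure $g_\rho$ with holonomy $\rho$, angles $\theta_e(\rho)$ and conformal boundary $c(\rho)$. It is $d_L$-continuous in $\rho$, and $g_{\rho_0}=g$.*

*Conversely, if $g_n\to g$ in $\mathcal C$, then for large $n$ the structure $g_n$ is isotopic to $g_{\rho_n}$, where $\rho_n\to\rho_0$ is its suitably conjugated holonomy.*

*Proof.* We first define $\operatorname{dev}_\rho$ near $\Sigma$. Near a marked point, use $I_\rho\circ(r,\beta_e\varphi,y)$. At a vertex, deform the spherical developing map of the link as we did for the boundary, and cone it off from the fixed point of $\rho(\Gamma_v)$. Near an incident edge this again has the form $I_\rho\circ(r,\beta_e\varphi,y)$.

The isometries $I_\rho$ at the two ends of an edge differ by a small screw motion along the axis. Interpolate between them by
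$$\operatorname{dev}_\rho=I_\rho\circ\big(r,\ \beta_e\varphi+\tau_\rho(y),\ y+\lambda_\rho(y)\big), \tag{8}$$
with $\tau_\rho,\lambda_\rho$ constant near the ends. On a closed edge, use (8) with linear $\tau_\rho,\lambda_\rho$.

Extend $\operatorname{dev}_\rho$ equivariantly over the remaining compact part of $\bar M\setminus\Sigma$, smoothly in $\rho$, with values in $\bar{\mathbb H}^3$ and with the boundary values already chosen. Let $g_\rho$ be the pulled-back metric. The family $x^2g_\rho$ is smooth on $\bar M\setminus\Sigma$. Together with the formulas near $\Sigma$, this gives bi-Lipschitz continuity.

For the converse, choose representatives $g_n$ that are $(1+o(1))$-bi-Lipschitz to $g$. By Lemma 6 they have charts on a fixed finite cover of $\bar M$. Uniformly bi-Lipschitz embeddings of a half-space that converge locally uniformly also converge uniformly on its closure. So normalized developing maps $\operatorname{dev}_n$ converge to $\operatorname{dev}$, uniformly on compact subsets of the universal cover of $\bar M\setminus\Sigma$. After conjugation by elements tending to $1$, their holonomies $\rho_n$ lie in $\mathcal S_{\rm cone}$ and tend to $\rho_0$.

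Outside a small neighbourhood of $\Sigma$, the formula $\operatorname{dev}_{\rho_n}^{-1}\circ\operatorname{dev}_n$ defines a local isometry from $g_n$ to $g_{\rho_n}$ that is close to the identity. Along an edge, including its marked ends, both developing maps come from charts into the same $\bar V_{\theta_e(\rho_n)}$. So the isometry extends across the edges.

Near a vertex $v$, the isometry preserves the distance to $v$, which is the developed distance to the fixed point of $\rho_n(\Gamma_v)$. So it extends over a standard ball by coning.

We obtain a local isometry of $\bar M$ that is $C^0$-close to the identity. It is a covering of degree one, hence a homeomorphism. A homeomorphism of a compact polyhedral pair that is close enough to the identity is isotopic to it [Si]. ∎

## 5. Proof of Theorem A

For a cocycle $\zeta$, call a smooth map $\sigma:\widetilde{M_r}\to\mathfrak g$ *automorphic* if
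$$\sigma(\gamma p)=\operatorname{Ad}\rho_0(\gamma)\,\sigma(p)+\zeta(\gamma)\qquad(\gamma\in\Gamma).$$
Such maps are sections of an affine bundle modelled on $E$, so they can be patched by partitions of unity. The form $d\sigma$ descends to a closed $E$-valued form. If that form is exact, then $\zeta$ is a coboundary.

**Lemma 10.** *Let $\zeta\in T_{\rho_0}\mathcal S$ satisfy $d\theta_e(\zeta)=0$ and $dq_v(\zeta)=0$ for all $e$ and $v$. Let $\mu$ be a smooth Beltrami differential, vanishing near the marked points, that represents $dc(\zeta)$. Then there is an automorphic $\sigma$ such that $\omega_0=d\sigma$ has the following properties.*

1. *If $\mu=0$, then $\omega_0$ satisfies the hypotheses of Proposition 4.*
2. *If all angles are $\le\pi$, then $\omega_0$ is bounded, $a(\omega_0)$ and $\operatorname{tr}\omega_0$ are in $L^2$, and $\limsup_{x\to0}|\omega_0|\le2\|\mu\|_\infty$.*

*Proof.* *Construction near infinity.* The derivative of $\operatorname{dev}_\rho$ in the direction $\zeta$ is an automorphic vector field on the boundary. It is projective near the marked points. Its $\bar\partial$-derivative represents $dc(\zeta)$, so it equals $\mu-\bar\partial W$ for some smooth vector field $W$ on the closed surface that vanishes at the marked points. Note that $W$ is holomorphic near them. Adding $W$ gives an automorphic field $f\partial_w$ with $f_{\bar w}=\mu$.

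In a projective coordinate, put
$$j_f(w_0)=\big(f(w_0)+f_w(w_0)(w-w_0)+\tfrac12f_{ww}(w_0)(w-w_0)^2\big)\partial_w\in\mathfrak g .$$
This is independent of the coordinate and reproduces projective fields, so it is automorphic. Its differential is
$$dj_f=\big(\mu+\mu_w(w-w_0)+\tfrac12\mu_{ww}(w-w_0)^2\big)\partial_w\,d\bar w_0+\tfrac12f_{www}(w-w_0)^2\partial_w\,dw_0. \tag{9}$$

Let $\Pi$ be a collar retraction whose fibres are orthogonal to the boundary, with $\Pi(w,x)=w$ near the marked points. In every chart, $\Pi(w,x)=w+O(x^2)$. Set $\sigma=j_f\circ\Pi$ on the collar.

*Estimates away from marked points.* Let $(e_j)$ be $x$ times the coordinate frame. At the point $(w_1,x)$, the Killing fields
$$x\partial_w,\qquad(w-w_1)\partial_w,\qquad x^{-1}(w-w_1)^2\partial_w$$
and their multiples by $i$ form a frame of $E$. By homogeneity, their components in $(e_j)$ are constant.

By (9), the matrix of $\omega_0$ in $(e_j)$ is therefore smooth up to $x=0$. It is $O(x^2)$ away from $\operatorname{supp}\mu$. Its boundary value kills $e_3$, and on horizontal vectors $V\in\mathbb C$ its real and imaginary parts are $V\mapsto\mu\bar V$ and $V\mapsto\pm i\mu\bar V$. This boundary value is symmetric, traceless, and of norm $2|\mu|$.

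Consequently the 1-form dual to $a(\omega_0)$ is smooth up to the boundary, and so $\operatorname{curl}a(\omega_0)=O(x^2)$. If $\mu\ne0$, add $\chi\,a(\omega_0)/2i$ to $\sigma$, where $\chi$ is a smooth cutoff supported in the collar, away from $\Sigma$, and equal to $1$ near $\operatorname{supp}\mu$. This changes $\omega_0$ by $O(x)$. By (2) and (4), it makes $a(\omega_0)$ and $\operatorname{tr}\omega_0$ of size $O(x^2)$. The volume density is $x^{-3}$, so terms of size $O(x^2)$ are in $L^2$.

*Estimates near a marked point.* Put $\kappa=2\pi/\theta_e>1$. Then $W=w(a_0+a_1w^\kappa+a_2w^{2\kappa}+\cdots)\partial_w$. So $\sigma$ is a constant plus the locally bounded section $j_W\circ\Pi$, and (9) gives
$$|\omega_0|\le Cx^2|w|^{\kappa-2}.$$
This is square integrable because $\kappa>1$. It is $O(x^2)$ when $\theta_e\le\pi$.

*Near an interior point of an edge.* Since $\zeta$ is a coboundary on the meridian, we may take $\sigma$ constant.

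*Near a vertex $v$.* The restriction of $\zeta$ to $\Gamma_v$ is tangent to the representations with a fixed point. Up to a coboundary, it therefore takes values in the algebra $\mathfrak k$ of rotations about $v$. Since $\mathfrak g=\mathfrak k\oplus i\mathfrak k$, it is a $\mathfrak k$-coboundary on each meridian.

Take $\sigma$ to be a constant plus a $\mathfrak k$-valued automorphic map on the link, locally constant near the cone points, extended to be constant along rays. At distance $r$ from $v$ we have $|\omega_0|=O(1/r)$, which is in $L^2$. The fields in $\mathfrak k$ have values of size $O(r)$, so $\operatorname{Re}\omega_0$ is bounded.

If $n_v=3$, the level sets of the three angles in the six-dimensional space $\operatorname{Hom}(\Gamma_v,G)$ are locally conjugacy classes. In that case we take $\sigma$ constant. This covers all vertices when the angles are $\le\pi$.

*Patching.* Choose $\sigma$ arbitrarily elsewhere. Patch with a Lipschitz partition of unity that is smooth on $M_r$ and constant near the vertices and near $\partial\bar M$. On overlaps, the local choices differ by bounded $H^1$ sections. These have bounded derivative when the angles are $\le\pi$. Both assertions follow. ∎

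*Proof of Theorem A.* Consider
$$\Phi=\big(c,(\theta_e),(q_v)\big):\ \mathcal S\to\mathcal T\times\mathbb C^{\mathcal E}\times\prod_v\mathbb R^{2n_v-6}.$$
Suppose $d\Phi(\zeta)=0$. Apply Lemma 10 with $\mu=0$, and then Proposition 4. It follows that $\zeta$ is a coboundary, so $\zeta=0$. Every deformation through structures has $dq_v=0$, so this proves infinitesimal rigidity.

By (7), $\Phi$ is a local diffeomorphism. Hence $(c,(\theta_e))$ is a local diffeomorphism from $\mathcal S_{\rm cone}$ to $\mathcal T\times\mathbb R^{\mathcal E}$. By Proposition 9, $(c,\Theta)$ is continuous at $g$, is injective near $g$, and has a continuous local inverse. Since $g$ was arbitrary, the theorem follows. ∎

In particular, $d_L$ separates points of $\mathcal C$.

## 6. Proof of Theorem B

Assume all angles are $\le\pi$. Let $c_t$ be a smooth path in $\mathcal T$ with $c_0=c(g)$. Let $g_t=g_{\rho_t}$ be its local lift with fixed angles. Since the links are rigid, we may construct the developing maps so that $\operatorname{dev}_t=I_t\circ\operatorname{dev}$ near each vertex and marked point. We claim that
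$$\limsup_{t\to0}\frac{d_L(g_t,g)}{|t|}\le C_0\|\dot c_0\|_{\mathcal T}. \tag{10}$$

Smooth Beltrami differentials vanishing near the marked points are weak-\* dense in the unit ball of $L^\infty$, and $\mathcal T$ is finite-dimensional. So it suffices to prove (10) with $\|\mu\|_\infty$ on the right, for each such $\mu$ representing $\dot c_0$.

**Step 1: a bounded harmonic representative.** Take $\sigma$ from Lemma 10 and $s$ from Proposition 3. Put $\omega=d\sigma-Ds$. The volume of $M$ is infinite and $Ds\in L^2$. So as $R\to\infty$, the averages of $|\omega|^2$ over $B(p,R)$ have limit superior at most $4\|\mu\|_\infty^2$. Proposition 5 gives
$$\sup|\omega|\le C_0\|\mu\|_\infty \tag{11}$$
with an absolute constant $C_0$.

It follows that $Ds$ is bounded, so $|\nabla s|\le C(1+|s|)$. Thus $1+|s|$ varies by a bounded factor on unit balls. These balls have volume bounded below, and $s\in L^2$. Hence $s$ and $\nabla s$ are bounded. These two bounds depend on $g$ and will be used only qualitatively.

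**Step 2: a change of gauge.** Let $u$ be the automorphic vector field $\partial_t\operatorname{dev}_t|_{t=0}$, so that $\dot g_0=\mathcal L_ug$. Put
$$Y_1=\operatorname{Re}\sigma-u,\qquad Y=Y_1-\operatorname{Re}s .$$
These are vector fields on $M_r$. The symmetric part of $\operatorname{Re}D\phi$ is the symmetric part of $\nabla\operatorname{Re}\phi$ for any local section $\phi$. Therefore
$$\dot g_0+\mathcal L_Yg=2\operatorname{Re}\omega. \tag{12}$$

By (8) and the construction of $\sigma$, both $Y_1$ and $\nabla Y_1$ are locally bounded on $M$. Also, $Y_1$ is smooth on $\bar M\setminus\Sigma$ and tangent to the boundary. Near a marked point, $Y_1x=x\operatorname{Re}W_w$. Hence $Y\log x$ is bounded.

Since $\nabla Y$ is locally bounded, parallel transport around small loops controls $Y$ near $\Sigma$. Near a vertex $v$, the holonomy fixes no non-zero vector, so $|Y|=O(d(\cdot,v))$. Near an interior point of an edge, the component of $Y$ normal to the edge is $O(r)$. So no trajectory reaches $\Sigma$ or infinity in finite time, and $Y$ has a complete flow $\psi_t$ on $M_r$.

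Next we show that
$$\dot g_t+\mathcal L_Yg_t\longrightarrow2\operatorname{Re}\omega\quad\text{uniformly as }t\to0. \tag{13}$$
Near the vertices and marked points, $g_t=g$. Near the rest of $\Sigma$, formula (8) gives
$$g_t=dr^2+\sinh^2r\,(d\varphi+\tau_t'\,dy)^2+\cosh^2r\,(1+\lambda_t')^2dy^2 .$$
The forms $\sinh^2r\,d\varphi$ and $dy$ have bounded covariant derivatives there. On the remaining compact part of $\bar M\setminus\Sigma$, the family $x^2g_t$ is smooth. Thus $\dot g_t\to\dot g_0$ uniformly, and $g_t\to g$ in the $C^1$ norm of $g$.

It follows that $\mathcal L_{\operatorname{Re}s}(g_t-g)\to0$ uniformly, and that $\mathcal L_{Y_1}(g_t-g)\to0$ uniformly near $\Sigma$. Away from $\Sigma$, the tensor $x^2\mathcal L_{Y_1}(g_t-g)$ is smooth up to the boundary, smooth in $t$, and zero at $t=0$. With (12), this proves (13).

Now $\partial_t(\psi_t^*g_t)=\psi_t^*(\dot g_t+\mathcal L_Yg_t)$. By (11) and (13), the metric $\psi_t^*g_t$ is $\exp\big(|t|(C_0\|\mu\|_\infty+o(1))\big)$-bi-Lipschitz to $g$.

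Since $Y\log x$ is bounded, the maps $\psi_t$ are uniformly bi-Lipschitz for $x^2g$ when $t$ is small. They therefore extend to an isotopy of $(\bar M,\Sigma)$. This proves (10).

**Step 3: lifting paths.** The estimate (10) holds at every point of $\mathcal C_\theta$, with the same constant. So a partial lift of a smooth path $[0,1]\to\mathcal T$ is Lipschitz for $d_L$. By Corollary 7 it converges at the end of its interval of definition, and by Theorem A it then continues.

Thus every smooth path lifts, and the local homeomorphism $c:\mathcal C_\theta\to\mathcal T$ is a covering. Since $\mathcal T$ is simply connected, each component maps homeomorphically onto $\mathcal T$. Integrating (10) along a Teichmüller geodesic gives the stated inequality. ∎

## 7. Proof of Theorem C

We make two particles collide while the conformal boundary stays non-degenerate. Put $\delta=2\pi-\theta\in(0,\pi)$ and $\alpha=2\pi-2\delta\in(0,2\pi)$.

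**Two particles.** Let $\ell_0$ and $\ell$ be geodesics of $\mathbb H^3$ meeting orthogonally at $o$. Let $\Lambda_\pm$ be the two opposite open wedges of angle $\delta$, with edge $\ell_0$, whose bisecting half-planes contain the two halves of $\ell$. Since $\delta<\pi$, they lie on opposite sides of the plane through $o$ orthogonal to $\ell$. In $\bar{\mathbb H}^3$, their closures meet the closure of that plane only along $\bar\ell_0$.

Let $T_\lambda$ be the screw motion along $\ell$, towards $\Lambda_+$, of small complex length $\lambda$ with $\operatorname{Re}\lambda\ge0$. Remove $\Lambda_-$ and $T_\lambda\Lambda_+$ from $\mathbb H^3$, and glue the two faces of each wedge by rotation about its edge. Call the result $N_\lambda$. There are three cases.

* If $\lambda=0$, then $N_0=V_\alpha$.
* If $\operatorname{Re}\lambda>0$, the wedges have disjoint closures in $\bar{\mathbb H}^3$. So $N_\lambda$ is a structure on a ball, with two singular lines of angle $\theta$ at distance at most $\operatorname{Re}\lambda$.
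* If $\lambda\ne0$ is imaginary, the closures meet only at $o$. They are still disjoint at infinity.

The conformal boundary of $N_\lambda$ is obtained by removing two lunes from the sphere and gluing their sides by Möbius maps. For every $\lambda\ne0$ the closed lunes are disjoint. So the marked conformal boundary varies continuously on $\{\operatorname{Re}\lambda\ge0,\ \lambda\neq0\}$.

**A chain of half-spaces.** Let $m=2\operatorname{genus}(S)+2\ge4$. In $V_\alpha$, take a half-space $H$ at distance $d_0$ from the axis, where $\tanh^2d_0=\cos(\alpha/m)$, with common perpendicular ending at $o$.

Its boundary plane is orthogonal to its image under rotation by $\alpha/m$. It subtends an angle $2\psi$ around the axis, with $\cos\psi=\tanh d_0$, so $\psi<\alpha/m$. Its $m$ rotated copies therefore form a closed chain. Consecutive members meet orthogonally, and other pairs have disjoint closures.

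This chain persists in $N_\lambda$ for small $\lambda$. Indeed, away from $\bar\ell_0$ the faces and gluing maps vary smoothly with $\lambda$. So does the developing map of a fixed compact neighbourhood of the chain in the compactification. The holonomy around the chain has an $m$-th root $R_\lambda$ close to the rotation by $\alpha/m$. By the implicit function theorem, we can adjust $d_0$ to obtain a half-space $H_\lambda$ with $\partial H_\lambda\perp R_\lambda\partial H_\lambda$. The half-spaces $R_\lambda^jH_\lambda$ descend to a chain with the same intersection pattern, disjoint from the singular lines.

**Reflection.** Let $Q_\lambda$ be the complement in $N_\lambda$ of the open half-spaces of the chain. Colour its $m$ faces alternately with two colours. Take four copies of $Q_\lambda$, indexed by $(\mathbb Z/2)^2$. Glue two copies along the faces of the $i$-th colour when their indices differ by the $i$-th generator.

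Four right angles meet at each edge of $Q_\lambda$, so no new singularities appear. For $\operatorname{Re}\lambda>0$ we obtain a structure $M_\lambda$ with eight particles of angle $\theta$, depending continuously on $\lambda$.

For real $\lambda>0$, all the planes used are orthogonal to the plane through $o$ perpendicular to $\ell_0$. So $M_\lambda$ is Fuchsian, over a closed oriented surface of Euler characteristic $4-2m+m=\chi(S)$.

Follow the path $\lambda=\varepsilon e^{it}$, $0\le t<\pi/2$, for a small fixed $\varepsilon>0$. By continuity, all the $M_\lambda$ are structures on $S\times[-1,1]$ with the same eight vertical lines. As $t\to\pi/2$, the lunes and the chain converge to a non-degenerate configuration at infinity, so $c(M_\lambda)$ converges in $\mathcal T$.

However, the distance between two distinct particles tends to $0$. This distance is a positive continuous function on $\mathcal C_\theta$, so the path leaves every compact set. In particular, $c$ is not a homeomorphism onto $\mathcal T$, either on $\mathcal C_\theta$ or on the component containing this path. ∎
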